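\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\def\g{\mathfrak g}
\def\n{\mathfrak n}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fc{\mathfrak c}
\def\fd{\mathfrak d}
\def\fl{\mathfrak l}
\def\fm{\mathfrak m}
\def\fp{\mathfrak p}
\def\fz{\mathfrak z}
\def\CO{\mathcal O}
\def\CJ{\mathcal J}
\def\CK{\mathcal K}
\def\CZ{\mathcal Z}
\def\bG{\mathbb G}
\def\bP{\mathbb P}
\def\bZ{\mathbb Z}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Hom}{Hom}

\title{Detecting endotrivial modules for finite group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An endotrivial module for a finite $p$-group is determined by its restrictions to a few types of small subgroups. We prove a detection theorem of this kind for all finite group schemes, connected or not, whose identity component is not diagonalizable. It is unconditional in characteristic $2$ and in characteristic $p\geq5$. In characteristic $3$ it requires a hypothesis on simple subquotients. In characteristic $2$, where the simple Lie algebras have not been classified, we deduce that a restricted Lie algebra with no central torus and with center of codimension greater than $28$ has no endotrivial modules other than the syzygies of one dimensional modules.
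\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper, $G$ denotes a finite group scheme over an algebraically closed field $k$ of characteristic $p>0$. A finite dimensional $G$-module $M$ is endotrivial when $M\otimes M^*$ is the direct sum of $k$ and a projective module. Such modules are the invertible objects of the stable category, and their stable classes make up an abelian group $T(G)$.

For finite groups the theory is well developed. Dade \cite{D} showed that the endotrivial modules of an abelian $p$-group are syzygies of $k$, and Puig \cite{Pu} proved finite generation. Carlson and Th\'evenaz \cite{CT1,CT2} settled the case of all $p$-groups. The central step in their work is a detection theorem: for a noncyclic $p$-group, restriction to the subgroups of order $p^2$ and to the quaternion subgroups of order $8$ is injective on $T(G)$.

Less is known for group schemes. Endotrivial modules can be recognized by their Jordan types \cite{CFP}, and constructed from line bundles on the projective support variety \cite{Ba}. Carlson and Nakano \cite{CN1} computed $T(G)$ for the first Frobenius kernels of $SL_2$, of proper parabolic subgroups and of their unipotent radicals. In \cite{CN2} they showed that any $G$ has finitely many endotrivial modules of each dimension, and they left finite generation open. A basic difficulty is that there are no Sylow subgroups, and hence no transfer argument leading to the unipotent case.

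Our main result, which we call the ``Detection Theorem'', applies to every $G$ whose identity component $G^0$ is not diagonalizable. (Otherwise Clifford theory leads back to finite groups.) It states that an endotrivial module is stably one dimensional as soon as this is true on every \emph{basic} subgroup scheme (Theorem~\ref{detect}). Modulo a connected diagonalizable normal subgroup, a basic group scheme is unipotent of order at most $p^2$, or is $(SL_2)_1$ with $p$ odd, or belongs to a family in characteristic $2$ modeled on the subalgebra $A(1)$ of the Steenrod algebra.

The endotrivial modules of the basic group schemes can be listed. So the theorem gives a complete set of invariants for $T(G)$ modulo the group $X(G)$ of one dimensional modules, and finite generation follows. For $p\geq 5$ it shows that $X(G)$ has index at most two in the full torsion subgroup of $T(G)$, whatever the finite group $G/G^0$ may be (Theorem~\ref{torsion}). For a restricted Lie algebra in characteristic $2$ with no central torus and with center of codimension greater than $28$, it yields $T(G)=\bZ\oplus X(G)$ (Theorem~\ref{lie}). In particular, $T(G)\cong\bZ$ for every simple restricted Lie algebra of dimension greater than $28$ in characteristic $2$, although no list of these algebras exists.

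There are two limitations. For $p=3$ we must exclude simple subquotients that have neither a nontrivial grading nor a subalgebra of small codimension, and we do not know whether any exist. Also, for general $G$ we do not determine which values of the invariants are realized.

Section 2 introduces the norm, whose image measures the obstruction to splitting off a one dimensional summand. In Section 3 we reduce to groups that are simple or have a normal $\alpha_p$. The tool is a projective hypersurface of low degree, which takes over the role of the complex of $p$-subgroups in Webb's theorem \cite{W}. Simple groups are treated in Section 4 by means of the jet scheme of $G/H$. The classification of simple Lie algebras enters there, and only for $p\geq5$. The proof is completed in Section 5, and the applications are in Section 6. In the last section we compute the endotrivial modules of the exceptional family.

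\section{Norms and split modules}

We first fix terminology. A \emph{group} is a finite group scheme, $kG$ is its group algebra, and $|G|=\dim kG$. We write $\ind$ for the right adjoint of restriction, and refer to \cite{Jan} for general facts. A group is \emph{elementary} if it is isomorphic to $\bG_{a(r)}\times E$, with $r\geq0$ and $E$ an elementary abelian $p$-group. We call $G$ \emph{admissible} if $G^0$ is not diagonalizable. Equivalently, $G$ contains a copy of $\alpha_p=\bG_{a(1)}$ \cite[IV, \S3, 3.7]{DG}. Groups of height one are identified with restricted Lie algebras, and an element $x$ with $x^{[p]}=0$ is called \emph{null}.

Three known results are used repeatedly.
\begin{itemize}
\item[(P)] A finite dimensional module is projective if it is projective on every elementary subgroup \cite{FP,Su}.
\item[(D)] If $G$ is commutative and unipotent, then $T(G)$ is generated by $\Omega k$ \cite[Lemma 3.3]{CN1}.
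\item[(R)] If $X(G)$ is trivial and $M$ is endotrivial, then the representations isomorphic to $M$ form an open subset of the variety of representations of that dimension \cite[Lemma 2.3]{CN2}.
\end{itemize}
In the situation of (R), $M$ is stable under every connected algebraic group of algebra automorphisms of $kG$, since its stabilizer is an open subgroup.

Let $G$ be admissible and let $M$ be endotrivial. Then $\dim M$ is prime to $p$. The stable endomorphism ring of $M$ is $k$, so $M$ has exactly one nonprojective indecomposable summand.

\begin{defi}
An endotrivial module for an admissible group is \emph{split} if it is the direct sum of a one dimensional module and a projective module. It is \emph{critical} if it is not split, but is split on every proper admissible subgroup.
\end{defi}

The dual of a critical module is critical. Our aim is to find the groups that have critical modules.

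\begin{lemma}\label{diag}
Let $D$ be a connected diagonalizable normal subgroup of an admissible group $G$. Every indecomposable endotrivial $G$-module $M$ is the tensor product of a one dimensional module and an endotrivial $G/D$-module.
\end{lemma}

\begin{proof}
The $D$-weight spaces of $M$ are $G^0$-modules, and exactly one of them, $M_\chi$, is not projective. So $\chi$ is fixed by $G$, and $M=M_\chi$. The restriction of $\det M$ to $D$ is $\chi^{\dim M}$, and $\chi$ has $p$-power order. Hence $D$ acts trivially after a twist by a power of $\det M$. Finally, a $G/D$-module is projective if and only if it is projective over $G$.
\end{proof}

For an $H$-module $V$, set $\nu_H(V)=\Lambda_HV$, where $\Lambda_H$ is a nonzero left integral of $kH$. The elements of $\nu_H(V)$ are the \emph{norms}. They are the invariants for which the corresponding map $k\to V$ factors through a projective module. The following properties are immediate.
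\begin{itemize}
\item If $V$ is projective, then $\nu_H(V)=V^H$. If $H$ is admissible, then $\nu_H(k)=0$.
\item Frobenius reciprocity identifies $\nu_G(\ind_H^GV)$ with $\nu_H(V)$.
\item If $H$ acts on an affine variety, then a norm in the coordinate ring vanishes at every point with admissible stabilizer.
\end{itemize}
If $N$ is normal in $G$, then the line $k\Lambda_N$ is stable under conjugation. So $\Lambda_NkG=kG\Lambda_N$, and $\nu_N$ takes $G$-modules to $G/N$-modules. The condition $\nu_N(V)=0$ passes to subquotients.

\begin{lemma}\label{split}
Let $M$ be an endotrivial $G$-module, and let $H$ be an admissible subgroup with $M|_H=k\oplus P$, where $P$ is projective. Then $M$ is split under either of the following conditions.
\begin{itemize}
\item[(a)] Some vector in $M^H\setminus\nu_H(M)$ spans a $G$-submodule, and the same holds for $M^*$.
\item[(b)] $H$ is normal, and $\nu_H(M)$ and $\nu_H(M^*)$ are projective over $G/H$.
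\end{itemize}
\end{lemma}

\begin{proof}
The pairing between $P^H$ and $(P^*)^H$ is zero, because $\nu_H(k)=0$. So the two vectors in (a) pair nontrivially, and $M$ has a one dimensional summand. In (b), the injective submodule $\nu_H(M)$ has a one dimensional complement in $M^H$, and likewise for $M^*$. Thus (a) applies.
\end{proof}

\begin{lemma}\label{finite}
Let $N$ be normal in $G$, let $M$ be a $G$-module, and let $B$ be a finite dimensional commutative $G$-algebra with $\nu_N(B)=0$. Suppose that for the stabilizer $K$ of any $k$-point of $B$ we have $M|_K=\chi\oplus Q$, where $Q$ is projective and $\chi$ is a character trivial on $K\cap N$. Then $B$ has a filtration by $G$-stable ideals such that $\nu_N(M\otimes S)$ is projective over $G/N$ for every factor $S$.
\end{lemma}

\begin{proof}
The ideals of the orbits $G/K$ are $G$-stable, and their product is nilpotent. So there is a filtration whose factors are equivariant modules over the rings $k[G/K]$. Such a factor has the form $S=\ind_K^GW$, and
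\[
M\otimes S\cong\ind_K^G(\chi\otimes W)\oplus\ind_K^G(Q\otimes W).
\]
The second summand is injective, so its $N$-invariants are injective over $G/N$. It suffices to show that $\Lambda_N$ kills the first. The module $W_1=\ind_K^{KN}W$ is a quotient of $S|_{KN}$, so it is killed by $\Lambda_N$. Extend $\chi$ to $KN$, trivially on $N$. Then $\Lambda_N$ kills $\chi\otimes W_1$. Since $kG\Lambda_N=\Lambda_NkG$, it also kills $\ind_{KN}^G(\chi\otimes W_1)$, which is the first summand.
\end{proof}

\section{Reduction along normal subgroups}

In this section we construct an acyclic projective $G$-scheme on which all norms from a given normal subgroup vanish. Its \v{C}ech complex allows us to pass from the stabilizers to $G$.

\begin{lemma}\label{hyper}
Let $N$ be an admissible normal subgroup of $G$ of height one, with Lie algebra $\n$. There is a $G$-stable homogeneous principal ideal $(f)\subset k[\n]$, possibly zero, that contains $\nu_N(k[\n])$ and defines a subscheme $Y\subset\bP(\n)$ with the following properties.
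\begin{itemize}
\item[(a)] $H^0(Y,\CO_Y)=k$, and $H^i(Y,\CO_Y)=0$ for $i>0$.
\item[(b)] Every point of $Y$ has admissible stabilizer in $N$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d=\dim\n$. Let $\Delta(v)$ be the lowest coefficient of the characteristic polynomial of $\ad v$ that does not vanish identically. It is a $G$-invariant form of degree $d-r$, where $r\geq1$ is the least dimension of the generalized kernel of an operator $\ad v$.

We claim that $\Delta(w)\neq0$ if the centralizer $\n_w$ is a torus. A torus is generated, as a restricted Lie algebra, by one element. By semicontinuity, a general $v\in\n$ generates a restricted subalgebra of dimension at least $\dim\n_w$. This subalgebra centralizes $v$, so $\dim\n_w\leq r$. Since $\ad w$ is semisimple, the claim follows.

If $\Delta$ is constant, then every $\ad v$ is nilpotent. An element with toral centralizer would be central, and $\n$ would be a torus. So all stabilizers are admissible, all norms vanish, and we take $f=0$.

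Otherwise, let $I$ be the ideal generated by $\Delta$ and the norms, and let $f$ be the greatest common divisor of its elements. The ideal $(f)=(\Delta):((\Delta):I)$ is homogeneous. It is $G$-stable, because ideal quotients commute with flat base change. By the claim, every zero of $\Delta$ has admissible stabilizer. This gives (b), and shows that each irreducible factor of $\Delta$ divides every norm. Thus $1\leq\deg f\leq d-1$. The sheaf $\CO(-\deg f)$ on $\bP^{d-1}$ has no cohomology, and (a) follows.
\end{proof}

We call a group \emph{simple} if it has height one, is not commutative, and has no proper nontrivial normal subgroup.

\begin{prop}\label{normal}
Suppose that $G$ has a critical module $M$ and has no nontrivial connected diagonalizable normal subgroup. Then either $G$ is simple, or $G$ has a normal subgroup isomorphic to $\alpha_p$.
\end{prop}

\begin{proof}
Assume that neither holds. Let $N$ be a minimal nontrivial normal subgroup of height one. It is proper and admissible. By minimality, either $\n$ is generated by $[\n,\n]$, or it is abelian with zero $p$-map. In both cases $X(N)$ is trivial, so $M|_N=k\oplus P$ with $P$ projective. A $G$-stable line in $\n$ would generate $\n$, forcing $N\cong\alpha_p$. So the stabilizers in $G$ of the points of the scheme $Y$ of Lemma~\ref{hyper} are proper. They meet $N$ in admissible subgroups. By the Krull--Schmidt theorem they satisfy the hypothesis of Lemma~\ref{finite}.

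For a $G$-module $S$ with $\nu_N(S)=0$, consider the $G/N$-module
\[
\Phi(S)=\nu_N(M\otimes S).
\]
As a vector space it equals $(P\otimes S)^N$. Hence $\Phi$ is exact on such modules.

Cover $Y$ by the nonvanishing loci of finitely many homogeneous $G$-invariants of positive degree. Let $B$ be the coordinate ring of an intersection of these sets. Then $\nu_N(B)=0$, and $B$ is finite over the noetherian ring $R=B^G$. For a maximal ideal $\fm$ of $R$, the module $\Phi(B)/\fm^j\Phi(B)=\Phi(B/\fm^jB)$ is projective, by Lemma~\ref{finite} and exactness. Let $F_\bullet$ be a resolution of a simple $G/N$-module by free modules of finite rank. Then $\Hom_{G/N}(F_\bullet,\Phi(B))$ is a complex of finite $R$-modules which is exact in positive degrees modulo every $\fm^j$. By Krull's intersection theorem it is exact in positive degrees. So $\Phi(B)$ is injective, and hence projective.

The \v{C}ech complex $0\to k\to C^0\to\dots\to C^m\to0$ of the cover is exact. Applying $\Phi$ gives a finite exact sequence in which all terms after $\Phi(k)=\nu_N(M)$ are projective. Therefore $\nu_N(M)$ is projective. The same holds for $M^*$, and Lemma~\ref{split} shows that $M$ is split, a contradiction.
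\end{proof}

\section{Simple group schemes}

Throughout this section $G$ is simple, with Lie algebra $\g$. For a subgroup $H$, a \emph{jet} in $G/H$ is a morphism of $k$-schemes $\alpha_p\to G/H$. If $\Lie H$ has codimension $n$, then the jets form an affine space of dimension $n(p-1)$ on which $H$ acts. For $p=2$ this space is the $H$-module $\g/\Lie H$.

\begin{prop}\label{jets}
Let $H$ be a proper subgroup such that every jet in $G/H$ has admissible stabilizer in $H$. Then there is no critical $G$-module $M$ with $M|_H=k\oplus P$ and $P$ projective.
\end{prop}

\begin{proof}
Suppose that $M$ is such a module. Write
\[
\CO=k[G/H]=k[t_1,\dots,t_n]/(t_1^p,\dots,t_n^p),\qquad k[\alpha_p]=k[s]/(s^p).
\]
The scheme of morphisms $\alpha_p\to G/H$ has coordinate ring
\[
\CJ=\CO[\,t_{ij}:1\leq i\leq n,\ 1\leq j\leq p-1\,].
\]
The universal morphism is $t_i\mapsto\sum_{j<p}t_{ij}s^j$, where $t_{i0}=t_i$. Give $t_{ij}$ degree $j$. The group $G\times\alpha_p$ acts on $\CJ$, the second factor by translation of $s$. That factor acts through the derivation $\partial$ of degree one with $\partial t_{ij}=(j+1)t_{i,j+1}$. The map $\partial:\CJ_0\to\CJ_1$ is the differential $\CO\to\Omega^1_{\CO}$, whose kernel is $k$. The subring $R=k[t_{ij}^p:j\geq1]$ is fixed by $G\times\alpha_p$.

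We have $\CJ=\ind_H^GS$, where $S=k[t_{ij}:j\geq1]$ is the coordinate ring of the space of jets. By hypothesis $\nu_H(S)=0$, so $\nu_G(\CJ)=0$. For an equivariant $\CO$-module $V=\ind_H^GW$ with $\nu_G(V)=0$, set
\[
\Phi(V)=\nu_G(M\otimes V)=\nu_H(M\otimes W)=(P\otimes W)^H.
\]
This functor is exact on $\CO$-linear sequences. Put $C=(M\otimes\CJ)^G$ and $C'=\Phi(\CJ)\subset C$. Both are graded modules over $R[\partial]/(\partial^p)$.

\emph{Step 1: $C'$ is locally free over $R[\partial]/(\partial^p)$ away from the origin.}
Since $P$ is a summand of a free module, $C'$ is a summand of a finite sum of copies of $S$, as a graded $R$-module. In particular it is finite and free over $R$. So it suffices to show that $C'/\fm C'=\Phi(\CJ/\fm\CJ)$ is projective over $\alpha_p$ for each maximal ideal $\fm\neq R_+$.

The finite algebra $\CJ/\fm\CJ$ has one point, a nonconstant jet $\gamma$. Let $K\subset G\times\alpha_p$ be its stabilizer. Then $K\cap\alpha_p$ is trivial, so $K$ projects isomorphically onto a subgroup $K'$ of $G$. The admissible group $K\cap G=H_\gamma$ is normal in $K'$ and is proper in $G$. Since $G$ is simple, $K'\neq G$. Hence $M$ is split on $K'$, with character trivial on $H_\gamma$. Lemma~\ref{finite}, applied to the normal subgroup $G$ of $G\times\alpha_p$, and the exactness of $\Phi$ now give the assertion.

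\emph{Step 2: every element of $C'_1$ killed by $\partial^{p-1}$ lies in $\partial C'_0$.}
For a graded $k[\partial]/(\partial^p)$-module $V$, let $\CK(V)$ be the complex with $\CK^{2i}=V_{pi}$ and $\CK^{2i+1}=V_{pi+1}$, and with differentials $\partial$ and $\partial^{p-1}$. Let $m=n(p-1)$. Since $C'$ is free over $R$, the \v{C}ech complex on the elements $t_{ij}^p$ gives an exact sequence
\[
0\to C'\to L^1\to\dots\to L^m\to H^m_{R_+}(C')\to0.
\]
Each $\CK(L^i)$ is acyclic by Step 1. Therefore
\[
H^1\CK(C')\cong H^{1-m}\CK\bigl(H^m_{R_+}(C')\bigr).
\]
The right side is a subquotient of the component of degree $1-pm/2$. But $H^m_{R_+}(S)$ is zero in degrees greater than $-\sum\deg t_{ij}=-pm/2$. So $H^1\CK(C')=0$.

\emph{Step 3: an invariant vector.}
Let $m_0\in C_0=M^H$ span the summand $k$. The quotient $C/C'$ is free over $\CJ^G=S^H$ on the class of $m_0$. In it we have $\partial m_0=\eta m_0$ for an invariant $1$-form $\eta$. Since $\partial^p=0$, Jacobson's formula gives
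\begin{equation}\label{curv}
\eta^p+\partial^{p-1}\eta=0.
\end{equation}
For $y\in\g$, let $\eta(y)\in k$ be the value at the base point of the contraction of $\eta$ with $y$. Consider the jet $\gamma_y:a\mapsto\sum_{j<p}(y^ja)(0)\,s^j/j!$. For $a\in\CO$ we have
\[
\tfrac{d}{ds}\gamma_y^*(a)=\gamma_y^*(ya)+(y^pa)(0)\,s^{p-1}.
\]
As $\eta$ is invariant, its contraction with $y$ is killed by $y$. Thus
\[
\gamma_y^*\eta=\bigl(\eta(y)+\eta(y^{[p]})s^{p-1}\bigr)\,ds.
\]
Evaluating \eqref{curv} at $\gamma_y$ gives $\eta(y^{[p]})=\eta(y)^p$. Linearizing, we see that $\eta$ vanishes on the span of the elements $(\ad y)^{p-1}w$. This span is an ideal by polarization, and it is nonzero by Engel's theorem. Its iterated $p$th powers span $\g$. So $\eta$ vanishes at the base point, and by invariance $\eta=0$.

Thus $\partial m_0\in C'_1$. By Step 2 there is $c\in C'_0=\nu_H(M)$ with $\partial(m_0-c)=0$, which means that $m_0-c\in M^G$. The same argument applies to $M^*$. By Lemma~\ref{split}, $M$ is split, a contradiction.
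\end{proof}

For odd $p$ we also need a highest weight argument, of the kind used for $G_rT$-modules in \cite{CPS}.

\begin{prop}\label{graded}
Suppose that $p$ is odd, that $\g$ has a nontrivial $\bZ$-grading, and that $G$ has a critical module $M$. Then $\g\cong\mathfrak{sl}_2$.
\end{prop}

\begin{proof}
We may assume that $M$ is indecomposable. The grading respects the $p$-map, since $\g$ has no center. Write $\g=\n^-\oplus\g_0\oplus\n^+$ and $\fp^\pm=\g_0\oplus\n^\pm$. By simplicity, both $\n^\pm$ are nonzero. By (R), the algebraic group of pairs consisting of $t\in\bG_m$ and an isomorphism $M\cong M^t$ maps onto $\bG_m$. A suitable cocharacter of this group grades $M$, once the grading of $\g$ is multiplied by a positive integer.

Graded indecomposable modules are indecomposable \cite{GG}. So on any proper graded admissible subalgebra $\fl$, the module $M$ is the graded direct sum of a projective module and a line of some degree $a(\fl)$. This degree does not change on passing to a graded admissible subalgebra of $\fl$.

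Suppose that $a(\fp^+)=a(\fp^-)$, and shift so that both are zero. Let $Q^\pm$ be the projective parts of $M|_{\fp^\pm}$. Since $Q^+\neq0$, we have $M\neq M_0$. By symmetry, assume that the top degree $\lambda$ of $M$ is positive. Then $M_\lambda\subset Q^+\cap Q^-$. Consider the map
\[
F=u(\g)\otimes_{u(\fp^+)}Q^+\longrightarrow M.
\]
The module $Q^-$ is free over $u(\n^-)$, and $M_\lambda\cap\n^-Q^-=0$. So the map is injective on the submodule $u(\n^-)\otimes M_\lambda$. It is then injective on an injective hull of that submodule in the projective module $F$. Thus $M$ has a projective summand, a contradiction.

Hence $a(\fp^+)\neq a(\fp^-)$. It follows that $\g_0$ is a torus, and that no proper graded restricted subalgebra meets both $\n^+$ and $\n^-$. Choose $\g_0$-weight vectors $e$ and $f$, of the least positive and the greatest negative degree occurring in $\g$. Then $[e,f]\in\g_0$, so $e,f,[e,f]$ span a Lie subalgebra. Its $p$-closure is $\g$. So it is a nonsolvable ideal, isomorphic to $\mathfrak{sl}_2$. Its centralizer is zero and its derivations are inner, and therefore it equals $\g$.
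\end{proof}

\begin{defi}
A simple group is \emph{residual} if $p=3$, its Lie algebra $\g$ has no nontrivial $\bZ$-grading, and $\dim\g\leq4(d+1)$ whenever $d$ is the codimension of a proper restricted subalgebra.
\end{defi}

\begin{thm}\label{simple}
If a simple group $G$ has a critical module $M$, then $p$ is odd, and $G$ is either $(SL_2)_1$ or residual.
\end{thm}

\begin{proof}
Let $p=2$. Choose a null element $x\neq0$, and let $H$ be its centralizer, a proper admissible subgroup. Since $(\ad x)^2=0$, the element $x$ acts trivially on $\g/\Lie H$. So every jet has admissible stabilizer. Write $M|_H=\chi\oplus P$. Then $P/xP\cong xP$, so $\det P$ is the square of a character of $H$, and is trivial. As $\det M$ is trivial, so is $\chi$. This contradicts Proposition~\ref{jets}.

Now let $p$ be odd, and suppose that $G$ has a proper subgroup $H_0$ whose Lie algebra has codimension $d$, where
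\begin{equation}\label{small}
\dim\g>(p+1)(d+1).
\end{equation}
For any proper subgroup $H$, the group $G$ acts faithfully on $k[G/H]$. By complete reducibility, a torus in $\Lie H$ then acts faithfully on $\g/\Lie H$, so its dimension is at most the codimension of $\Lie H$. In particular $H_0$ is admissible, and $M|_{H_0}=\chi\oplus P$. Take $H=\ker\chi$, of codimension $n\leq d+1$. The stabilizer of a jet in $G/H$ has a Lie algebra of dimension at least $\dim\g-pn>n$, so it is admissible. This again contradicts Proposition~\ref{jets}. Together with Proposition~\ref{graded}, this settles the case $p=3$.

Let $p\geq5$. A minimal ideal $L$ of $\g$ has $p$-closure $\g$. So $L$ is a simple Lie algebra, and $\g$ is its $p$-closure in $\operatorname{Der}L$. By the classification theorem \cite{PS}, $L$ is classical, Melikian, or of filtered Cartan type. The classical algebras, the Melikian algebras and the Witt algebra $W(1;1)$ have nontrivial gradings. These extend to $\g$, and Proposition~\ref{graded} applies.

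Every other algebra of Cartan type is an algebra of derivations of a truncated polynomial ring $k[t_1,\dots,t_d]/(t_i^p)$ with $d\geq2$. It does not preserve the maximal ideal, and its dimension is at least $p^d-2$ \cite[Chapters 4 and 6]{St}. The $p$-closure of $L$ in these derivations maps onto $\g$ with central kernel. In it, the stabilizer of the maximal ideal has codimension at most $d$ and does not contain $L=[L,L]$. So its image in $\g$ is proper. Since $p^d-2>(p+1)(d+1)$, condition \eqref{small} holds, and this case does not occur.
\end{proof}

\section{The detection theorem}

It remains to treat groups with a normal $\alpha_p$. We begin with the structure of the central extensions that arise.

Suppose that $Z\cong\alpha_p$ is central in $G$, with Lie algebra $kz$, and that $G/Z=\bG_{a(r)}\times E$ with $r\geq1$. Let $A$ be the preimage of $\bG_{a(r-1)}\times E$, and let $\pi:G\to G/A=\alpha_p$ be the quotient map. For a homomorphism $\lambda$ from a group to $\bG_a$, let $\lambda^\vee$ be the transpose of multiplication by $\lambda$. It is the derivation of the group algebra given on points by $\lambda^\vee(g)=\lambda(g)g$.

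\begin{lemma}\label{structure}
With this notation, the following hold.
\begin{itemize}
\item[(a)] $A$ is commutative and is generated by elementary subgroups. Moreover $a^p=0$ for all $a\in\Rad kA$.
\item[(b)] There are $u\in\Rad kG^0$ and a homomorphism $\ell:A/Z\to\bG_a$ such that
\[
kG=\bigoplus_{i<p}kA\,u^i,\qquad u^p\in z\,kA,\qquad [u,a]=z\,\ell^\vee(a)\quad(a\in kA).
\]
Consequently $(u+a)^p=u^p+z^{p-1}(\ell^\vee)^{p-1}(a)$ for $a\in\Rad kA$.
\item[(c)] If $\ell$ is injective and some elementary subgroup is not contained in $A$, then $r=1$ and $u^p=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The Frobenius morphism of $G$ kills $Z$. So its image is $B^{(1)}$ for an elementary subgroup $B$, and $BZ=A$. This proves (a).

Since $k[G]$ is free over $k[\pi]/(\pi^p)$, the kernel $kA$ of $\pi^\vee$ lies in its image. The same is true for $G^0$. So we can choose $u\in\Rad kG^0$ with $\pi^\vee(u)=1$. Applying $\pi^\vee$ gives the direct sum and shows that $u^p\in kA$. Also $u^p$ is zero modulo $z$. The commutator is a biadditive map $G/A\times A/Z\to Z$, so it has the form $(h,g)\mapsto\pi(h)\ell(g)$. Thus, on points,
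\[
hg=\sum_{j<p}\frac{(\pi(h)\ell(g)z)^j}{j!}\,gh.
\]
Extending linearly in $h$ gives $ug=gu+z\ell(g)g$. The last assertion of (b) is Jacobson's formula.

In (c), the identity component of the given subgroup maps onto $\bG_{a(r)}$, so together with $Z$ it generates $G^0$. Hence $G^0$ is commutative and $u^p=0$. Then $\ell$ vanishes on $\bG_{a(r-1)}$, so $r=1$.
\end{proof}

\begin{defi}
A \emph{joker group} is a group $G$ in characteristic $2$ with center $Z\cong\alpha_2$, such that $G/Z$ is elementary and $G$ is not generated by its elementary subgroups.
\end{defi}

The use of the module $z^{p-1}M$ in the next proof comes from \cite{D,CT2} and \cite[Section 4]{CN1}. The added ingredient is to move its rank variety by algebra automorphisms.

\begin{prop}\label{central}
Suppose that $G$ has a critical module $M$ and a normal subgroup $Z\cong\alpha_p$. Then $G$ is unipotent of order at most $p^2$, or is a joker group.
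\end{prop}

\begin{proof}
We may assume that $G\neq Z$. By Lemma~\ref{split}, after replacing $M$ by $M^*$ if necessary, $\nu_Z(M)=z^{p-1}M$ is not projective over $G/Z$. It is projective on every proper subgroup of $G/Z$, since $M$ is split on the preimage. By (P), $G/Z=\bG_{a(r)}\times E$. So $G$ is unipotent and $Z$ is central. Assume that $|G|>p^2$.

Let $J=\Rad k(G/Z)$, and let $\Sigma\subset\bP(J/J^2)$ be the rank variety of $z^{p-1}M$ \cite{C}. It is closed and nonempty, and it misses the subspace belonging to any proper subgroup. By (R), it is stable under every connected group of algebra automorphisms of $kG$ preserving $kz$.

If $r=0$, then $G=Z\times E$. The linear automorphisms of $kE$ act transitively on $\bP(J/J^2)$, a contradiction. So $r\geq1$. The set $\Sigma$ misses the hyperplane belonging to $A/Z$. Hence it is a finite subset of the affine space of points $[u+a]$, $a\in\Rad kA$.

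Suppose that some $a\in\Rad kA$ has nonzero image in $J/J^2$ and satisfies $(\ell^\vee)^{p-1}(a)\equiv0$ modulo $z$. By Lemma~\ref{structure}(b), the maps $u\mapsto u+ta$, $t\in k$, define automorphisms fixing $kA$. They act on the affine space by translations and have no finite orbit. So no such $a$ exists. If $\ker\ell$ were nontrivial, then the group algebra of one of its subgroups of order $p$ would supply one. If $p$ were odd and $r\geq2$, then a lift of a generator of $\Lie(A/Z)$ would supply one, as $\ell^\vee$ takes that generator to a scalar. Thus $\ell$ is injective, and $r=1$ when $p$ is odd.

Suppose next that $r=1$ and $u^p=0$. Then $A=Z\times E$, and $\bG_m$ acts on $kG$ by scaling $u$ and $z$ and fixing $E$. The only finite orbit in the affine space is $[u]$, which belongs to the proper subgroup $G^0/Z$. So this case does not occur.

Let $p$ be odd, so that $r=1$ and $u^p\neq0$. The commutative Hopf algebra $kG^0$ is then $k[u]/(u^{p^2})$, and $u^p$ is a unit multiple of $z$. Since $p-1\geq2$, every $u'=u+a$ satisfies $(u')^p=\mu z$ with $\mu$ a unit of $kA$. As $M$ is split on $A$, the operator $(u')^p$ has one Jordan block of size $1$, and all others of size $p$. Because $p>2$, this forces $u'$ to have one block of size $1$, and all others of size $p^2$. Thus $z^{p-1}M=(u')^{p(p-1)}M$ is free over the image of $u'$. So $\Sigma$ is empty, a contradiction.

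Hence $p=2$. By Lemma~\ref{structure}(c), every elementary subgroup lies in $A$. Since $\ell$ is injective and $A\neq Z$, the center of $G$ is $Z$. So $G$ is a joker group.
\end{proof}

\begin{defi}
An admissible group $H$ is \emph{basic} if it has a connected diagonalizable normal subgroup $D$ such that $H/D$ is one of the following:
\begin{itemize}
\item[(i)] a unipotent group of order $p$ or $p^2$;
\item[(ii)] the group $(SL_2)_1$, with $p$ odd;
\item[(iii)] a joker group, with $p=2$.
\end{itemize}
\end{defi}

The main result is now a matter of assembling the reductions.

\begin{thm}[Detection Theorem]\label{detect}
Let $G$ be a finite group scheme whose identity component is not diagonalizable. If $p=3$, assume that no subquotient of $G$ is residual. Then the restriction map
\[
T(G)/X(G)\longrightarrow\prod_{H\ \mathrm{basic}}T(H)/X(H)
\]
is injective, where the product is over the basic subgroups of $G$.
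\end{thm}

\begin{proof}
Let $M$ be endotrivial and not split. Choose a minimal admissible subgroup $H$ on which $M$ is not split, and let $D$ be a maximal connected diagonalizable normal subgroup of $H$. An extension of connected diagonalizable groups is diagonalizable. So $H/D$ is admissible and has no nontrivial normal subgroup of this kind. By Lemma~\ref{diag}, it has a critical module. Proposition~\ref{normal}, Theorem~\ref{simple} and Proposition~\ref{central} show that $H$ is basic.
\end{proof}

\section{Applications}

Let $H$ be basic. By Lemma~\ref{diag}, $T(H)/X(H)\cong T(H/D)$, and there are three possibilities.
\begin{itemize}
\item If $k(H/D)$ is uniserial, then $T(H/D)$ has order at most two and is generated by $\Omega k$. We call $H$ \emph{periodic}.
\item For the other groups of type (i), $T(H/D)=\bZ\,[\Omega k]$ by (D).
\item In types (ii) and (iii), $T(H/D)=\bZ\,[\Omega k]\oplus\bZ/2$. The class of order two has dimension $p-1$ in type (ii) \cite[Section 7]{CN1}. It has dimension $1+|H/D|/2$ in type (iii), by Proposition~\ref{joker} below.
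\end{itemize}
For nonperiodic $H$, the \emph{degree} $d_H(M)$ is the integer $d$ such that $\Omega^{-d}M$ has finite order in $T(H)$.

The subgroups of $G$ form a closed subset of the union of the Grassmannians of $kG$. Let $\mathcal B$ be the subspace of nonperiodic basic subgroups. It is noetherian, so it has finitely many connected components.

\begin{lemma}\label{open}
For an endotrivial module $M$, the set of subgroups on which $M$ has a projective summand of codimension one is open. The function $H\mapsto d_H(M)$ is locally constant on $\mathcal B$.
\end{lemma}

\begin{proof}
Let $P$ be such a summand at $H$. Work with the universal subgroup over the henselization of the local ring at $H$. Then $P$ lifts to a projective module, whose dual is again projective. So the inclusion and the projection of $P$ lift, and their composite is invertible. These maps are defined over an \'etale neighborhood of $H$, whose image is open. For the last statement, note that $d_H(M)=d$ if and only if $(\Omega^{-d}M)^{\otimes2}$ is split on $H$.
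\end{proof}

\begin{thm}\label{torsion}
Let $G$ be as in Theorem~\ref{detect}, and let $TT(G)$ be the torsion subgroup of $T(G)$.
\begin{itemize}
\item[(a)] The degrees embed $T(G)/TT(G)$ in $\bZ^{\pi_0(\mathcal B)}$, and $TT(G)/X(G)$ is a finite elementary abelian $2$-group. In particular, $T(G)$ is finitely generated.
\item[(b)] Suppose that $p$ is odd or that $G$ has height one. Then $X(G)$ has index at most two in $TT(G)$. If moreover $G$ has a commutative unipotent subgroup whose group algebra is not uniserial, then $TT(G)=X(G)$.
\end{itemize}
\end{thm}

\begin{proof}
If all degrees of $M$ vanish, then $M\otimes M$ is split by the Detection Theorem. Since $X(G)$ is finite, this proves (a), except for the finiteness of $TT(G)$.

Let $M$ have finite order. If $p$ is odd and $M$ is not split on some basic subgroup, then $\dim M\equiv-1\pmod p$ by the list above. So dimension modulo $p$ embeds $TT(G)/X(G)$ in $\{\pm1\}$. Next let $p=2$ and let $G$ have height one. No joker group has height one. So a basic subgroup on which $M$ is not split has $k(H/D)\cong k[u]/(u^4)$. It is commutative, and hence is $D\times H/D$. Then projective modules have dimension divisible by $4$, and $\dim M\equiv-1\pmod 4$. The index is again at most two. If $G$ has a subgroup as in the last sentence of (b), then $M$ is split on it by (D), so $\dim M\equiv1\pmod{p^2}$. This proves (b).

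Finally let $p=2$, let $G$ be arbitrary, and let $H$ be basic. Exactly one $D$-weight space of $M$ has odd dimension. By the list, this dimension modulo $|H/D|$ determines the class of $M$ in $T(H)/X(H)$. So the class of $M$ in $TT(G)/X(G)$ is determined by its composition multiplicities modulo $|G|$. Thus $TT(G)$ is finite.
\end{proof}

For Lie algebras in characteristic $2$, the degrees can also be compared. The argument imitates the use of dihedral subgroups in finite group theory: if $x$ and $y$ are null, then $[x,y]$ commutes with both.

\begin{thm}\label{lie}
Let $p=2$, and let $G$ have height one. Suppose that the center of $\g=\Lie G$ contains no nonzero torus and has codimension greater than $28$. Then
\[
T(G)=\bZ\,[\Omega k]\oplus X(G).
\]
\end{thm}

By Lemma~\ref{diag}, the assumption on tori is only a normalization. We do not claim that $28$ is optimal. Some bound is needed, as the natural module for $\mathfrak{sl}_3$ shows.

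\begin{proof}
Let $M$ be endotrivial. Fix a null element $x\neq0$, with centralizer $\fc$. As a $\fc$-module, $\g/\fc$ is isomorphic to the submodule $[x,\g]$ of $\fc$.

\emph{Step 1: no restricted subalgebra $\fa$ of codimension at most $4$ in $\fc$ contains the center of $\g$ and has $kx$ as its set of null elements.}
A restricted Lie algebra whose null elements form a line has an abelian restricted subalgebra $\fb$ of codimension at most one \cite{F}. Here $\fb$ is the sum of a torus and the subalgebra generated by one $p$-nilpotent element $e$. If $\fa$ exists, then we obtain such a $\fb$ of codimension at most $5$ in $\fc$. The torus of $\fb$ has at most $5$ nonzero weights on $\fc$, hence on $\g$, so its dimension is at most $5$. Also $(\ad e)^6$ kills $\fc$, so $(\ad e)^{12}$ kills $\g$, and $e^{[2]^4}$ is central. Thus the center of $\g$ has codimension at most $5+5+4=14$ in $\fc$. If the center is nonzero, then it contains a nonzero null element, so $x$ is central and $\g=\fc$. If it is zero, then $\dim\g\leq2\dim\fc\leq28$. Both contradict the hypothesis.

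Let $\Xi\subset\bP(\fc/kx)$ be the closed set of classes of null elements. Taking $\fa=\fc$ in Step 1 shows that $\Xi$ is not empty. Let $d(y)$ be the degree of $M$ on $kx+ky$. It is locally constant on $\Xi$.

\emph{Step 2: $d$ is constant.}
Suppose not. If $d(y)\neq d(y')$, then the centralizer $\fa(y,y')$ of $y$ and $y'$ in $\fc$ has no null element $w$ outside $kx$. Otherwise (D) would give $d(y)=d(w)=d(y')$.

Assume that there is a nonconstant morphism from a smooth complete connected curve $C$ to $\Xi$. Choose $y'\in\Xi$ such that $d(y')$ differs from the value of $d$ on $C$. Let $y$ be the generic point of $C$. Let $\CZ\subset\fc\otimes\CO_C$ be the subbundle whose generic fiber is the restricted subalgebra generated by $x$ and $[y,y']$. Its fiber at any point $y$ is an abelian subalgebra of $\fa(y,y')$. So the $2$-map is a bundle map $F^*\CZ\to\CZ$, where $F$ is the Frobenius morphism, with kernel $kx$ in every fiber. Its cokernel is a line bundle of degree $-\deg\CZ\geq0$. The bracket with $y'$ maps the tautological line bundle, which has negative degree, to this cokernel. That map must vanish somewhere. At such a point, $[y,y']=w^{[2]}$ with $w\in\fa(y,y')$. The elements $s^2y+stw+t^2y'$ are then null, and they join $y$ to $y'$ in $\Xi$. This is a contradiction.

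So $\Xi$ is finite, and the cone of null elements of $\fc$ has dimension two. For $y\in\Xi$, let $U$ be a complement in $\fc$ to the centralizer of $y$. For $v$ near $y$, the operator $\ad v$ is injective on $U$ and kills $v^{[2]}$. Hence $v^{[2]}=0$ if and only if $v^{[2]}\in U$. Counting equations gives $\dim U\leq2$. Thus $\fa(y,y')$ has codimension at most $4$, contrary to Step 1.

\emph{Step 3: some syzygy of $M$ is split on $\fc$.}
Replace $M$ by a syzygy so that $d=0$. Then $\dim M\equiv1\pmod4$. So $M$ is split on the preimage of every null line in $\fc/kx$, whether that preimage is periodic or not. By (P) and Lemma~\ref{split}, $M$ is split on $\fc$.

\emph{Step 4: all degrees of $M$ agree.}
Let $\mathcal D$ be the projective variety of pairs $(\fd,\fz)$, where $\fd$ is a restricted subalgebra of $\g$, and $\fz$ is a central subspace of codimension two in $\fd$ containing $v^{[2]}$ for all $v\in\fd$. Every nonperiodic basic subalgebra occurs as some $\fd$. In general, either $\fz$ is a torus and $\fd$ is basic, or $\fd$ centralizes a nonzero null element. In both cases some $\Omega^{-n}M$ is split on $\fd$. The null cone of $\fd$ has dimension at least two, so $n$ is unique. By Lemma~\ref{open}, it is locally constant on $\mathcal D$.

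Let $V$ be the projective variety of null lines in $\g$. Two distinct points $x,y$ of $V$ generate a member of $\mathcal D$, in which $\fz$ is generated by $[x,y]$. They are joined in $V$, either by two lines through a null element of $\fz$, or by a curve as in Step 2. So $V$ is connected, and it has positive dimension because $\Xi\neq\emptyset$. It follows that the complement of the diagonal in $V\times V$ is connected. In this complement, the pairs contained in a member of $\mathcal D$ with a given value of $n$ form a closed set. These finitely many sets cover it, and they are disjoint, because $n$ can be read off from the subalgebra generated by the pair. Hence only one value $n$ occurs.

By Theorem~\ref{torsion}, $\Omega^{-n}M$ is split. The sum is direct because $\Omega k$ has infinite order.
\end{proof}

\section{Examples of torsion in characteristic two}

We close by showing that the joker groups cannot be omitted from the Detection Theorem. This section does not depend on Section 6.

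\begin{prop}\label{joker}
Let $G$ be a joker group. Then $T(G)=\bZ\,[\Omega k]\oplus\bZ/2$, and the class of order two is represented by a module of dimension $1+|G|/2$.
\end{prop}

\begin{proof}
As $G$ is not commutative, Lemma~\ref{structure} applies, with $A\neq Z$. By the definition, $\ell$ is injective and $A$ contains every elementary subgroup. By (D), $T(A)$ is infinite cyclic on $\Omega k$. So we must compute the kernel of restriction to $A$.

Let $B=k(A/Z)$, with integral $\Lambda_B$. By Lemma~\ref{structure}(a), we may write $kA=B\otimes k[z]/(z^2)$, with integral $\Lambda=z\Lambda_B$. The function $\ell$ generates $k[A/Z]$, and $B$ is a free $k[A/Z]$-module on $\Lambda_B$. Hence $B=k\Lambda_B\oplus\ell^\vee(B)$, and $B$ has no proper nonzero ideal stable under $\ell^\vee$. Replacing $u$ by some $u+a$, we may assume that $u^2\in k\Lambda$. If $u^2=0$, then $kG/kGu$ is free of rank one over $kA$. It is then projective over $G$ by (P), which is impossible. So we rescale $\Lambda$ to get $u^2=\Lambda$.

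Let $M$ be indecomposable, with $M|_A=km_0\oplus(kA\otimes U)$ and $U\neq0$. There are $b\in U$, $c\in U^*$ and $\theta\in kA\otimes\operatorname{End}(U)$ such that
\[
um_0=\Lambda b,\qquad ue=c(e)m_0+\theta e\quad(e\in U).
\]
The integral $u\Lambda$ of $G$ kills $M$, so $\theta$ has entries in $\Rad kA$. Write $\theta=\theta_0+z\theta_1$, where $\theta_0$ and $\theta_1$ are matrices over $B$. The coefficient of $z$ in the relation $u^2=\Lambda$ is
\[
\theta_0\theta_1+\theta_1\theta_0+\ell^\vee(\theta_0)=\Lambda_B(1+bc).
\]
If the proper ideal generated by the entries of $\theta_0$ were nonzero, it would contain $\Lambda_B$, and so would be stable under $\ell^\vee$. Hence $\theta_0=0$ and $bc=1$. Thus $U$ has dimension one, and after rescaling,
\[
um_0=\Lambda e,\qquad ue=m_0+z\theta_1e.
\]
Conversely, these formulas define a module of dimension $|A|+1$ for every $\theta_1\in B$. Its endomorphisms of trace zero form a module that is projective over $A$, hence over $G$ by (P). So it is endotrivial, and by its dimension it is not split. The family is irreducible, so its members are all isomorphic by (R). The kernel therefore has order two.
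\end{proof}

For an explicit series, let $r\geq2$, and give the scheme $\alpha_2\times\bG_{a(r)}$ the group law
\[
(s,t)(s',t')=\bigl(s+s'+t\,(t')^{2^{r-1}},\ t+t'\bigr).
\]
Here $\ell$ is the inclusion of $\bG_{a(r-1)}$ in $\bG_a$, so this is a joker group by Lemma~\ref{structure}(c). For $r=2$ its group algebra is $A(1)$, and the five dimensional module above is the Joker of Adams and Priddy \cite{AP}. In general the trivial module has complexity $r$. So torsion occurs for unipotent group schemes of arbitrarily large complexity, whereas for finite $2$-groups it is confined to the cyclic, quaternion and semidihedral groups \cite{CT2}.

\end{document}
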